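\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IK}{\mathbb K}
\newcommand{\IP}{\mathbb P}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\HH}{\mathsf H}
\newcommand{\WW}{\mathsf W}
\newcommand{\UU}{\mathfrak U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hol}{\operatorname{hol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

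\title[Homotopy groups of the plane Cremona group]{Detecting homotopy groups of\\ the plane Cremona group by cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the plane Cremona groups, endowed with the Euclidean topology of Blanc and Furter, have the following properties:
\begin{enumerate}
\item $\Cr_2(\IR)$ and $\Cr_2(\IC)$ are homeomorphic to open subsets of the LF-space $\IR^\infty$;
\item both groups are simply connected, which solves the planar case of a problem stated by Bergner and Zimmermann;
\item $\Cr_2(\IC)$ is not contractible. Its rational homotopy Lie algebra contains a free Lie algebra with as many generators of degree $2w-4$ as there are linearly independent cusp forms of weight $w$ for $\mathrm{SL}_2(\IZ)$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

Since Hilbert's fifth problem, two questions have been asked about every large transformation group: is it a manifold, and if so, which one? In this paper we study these questions for the {\em plane Cremona group} $\Cr_2(\IK)$, the group of birational transformations of the projective plane over $\IK=\IR$ or $\IK=\IC$.

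Shafarevich, Mumford and Serre asked which geometric or topological structures this group can carry, see the introduction of \cite{BF}. Blanc and Furter \cite{BF} showed that it has no structure of an infinite-dimensional algebraic variety compatible with its algebraic families. On the positive side, they proved the following

\begin{theorem}[Blanc-Furter]
The group $\Cr_2(\IK)$ carries a natural Hausdorff group topology which induces the usual topology on each algebraic subgroup.
\end{theorem}

This topology is called {\em Euclidean}. It is recalled in Section~\ref{s:top} and is the only topology on $\Cr_2(\IK)$ that we consider. It is neither locally compact nor metrizable. Its path components were determined in \cite{BZ}:

\begin{theorem}[Blanc-Zimmermann]\label{t:BZ}
The groups $\Cr_2(\IR)$ and $\Cr_2(\IC)$ are path-connected.
\end{theorem}

Bergner and Zimmermann \cite[\S1]{BeZ} state the next step as an open problem. They do so in every dimension, and we deal with the plane only.

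\begin{problem}\label{prob}
Describe the fundamental group of the Cremona group.
\end{problem}

They also exhibit the basic difficulty: a path of birational maps need not be given by polynomials with continuous coefficients, even locally. To our knowledge, none of the groups $\pi_i(\Cr_2(\IK))$, $i\ge1$, has been computed or shown to be non-zero in the literature.

Our starting point is the work of Banakh, Mine, Repov\v s, Sakai and Yagasaki \cite{BMRSY}, who recognize groups locally homeomorphic to LF-spaces from a tower of subgroups. They obtain general position from the group law: one compact set is moved off another by a right translation whose parameter avoids a third compact set \cite[Lemma 6.2]{BMRSY}. The birational maps of bounded degree form a tower of subsets rather than subgroups, but the translation argument still applies. The resulting model is the LF-space $\IR^\infty=\varinjlim\IR^n$.

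\begin{theorem}\label{t:man}
Each of the groups $\Cr_2(\IR)$ and $\Cr_2(\IC)$ is homeomorphic to an open subset of $\IR^\infty$.
\end{theorem}

Theorem~\ref{t:man} will be proved in Section~\ref{s:man}. By Heisey \cite{Hei}, homotopy equivalent $\IR^\infty$-manifolds are homeomorphic, so the topological type of $\Cr_2(\IK)$ is determined by its homotopy type. Theorem~\ref{t:man} also provides a universal covering group. We use it in Section~\ref{s:pi1} to solve Problem~\ref{prob} for the plane.

\begin{theorem}\label{t:pi1}
The groups $\Cr_2(\IR)$ and $\Cr_2(\IC)$ are simply connected.
\end{theorem}

One could now expect $\Cr_2(\IC)$ to be homeomorphic to $\IR^\infty$, or to the product of $\IR^\infty$ with a compact Lie group. Our main result shows that this is far from true. Let $S_w$ be the space of cusp forms of weight $w$ for $\mathrm{SL}_2(\IZ)$. Recall that the rational homotopy groups of a topological group form a graded Lie algebra under the Samelson product.

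\begin{theorem}\label{t:main}
The graded Lie algebra $\pi_*(\Cr_2(\IC))\otimes\IQ$ contains a free Lie algebra having $\dim S_w$ generators of degree $2w-4$ for every even $w\ge12$.
\end{theorem}

Since $S_{12}$ and $S_{16}$ are non-zero, we obtain

\begin{corollary}
The group $\pi_{20}(\Cr_2(\IC))$ is infinite, and the sum of the ranks of $\pi_i(\Cr_2(\IC))$, $i\le n$, grows at least exponentially in $n$. The group $\Cr_2(\IC)$ has non-zero rational homology in infinitely many degrees. Hence it is not homeomorphic to the product of an LF-space and a finite-dimensional manifold.
\end{corollary}

Theorem~\ref{t:main} is proved in Sections~\ref{s:flat}--\ref{s:main}. A birational map can be reached from the identity by changing one coordinate function at a time. In a family of maps, each of these functions takes values in a $\IP^1$-bundle. We substitute the characteristic classes of consecutive bundles into period polynomials of cusp forms. The period relations make the result independent of the factorization. The main difficulty is that the factors can degenerate while their product stays birational. This is handled in Proposition~\ref{p:spec}.

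Several ingredients come from earlier work. The rescaling at a point in Section~\ref{s:pi1} is taken from \cite{BZ}. Our graph of pencils is a variant of Wright's complex \cite{Wr}, and Lemma~\ref{l:chart} follows MacLane's method of approximating valuations \cite{ML}. Non-commutative period relations were introduced by Manin \cite{Ma}. The construction was suggested by the invariants of factorizations studied by Lin and Shinder \cite{LS} and by the modular symbols of Kontsevich, Pestun and Tschinkel \cite{KPT}.

Theorem~\ref{t:main} is a lower bound, and its proof works only over $\IC$. So the following questions remain.

\begin{problem}
Does the free Lie algebra of Theorem~\ref{t:main} exhaust $\pi_*(\Cr_2(\IC))\otimes\IQ$? Is the group $\Cr_2(\IR)$ contractible?
\end{problem}

\section{The Euclidean topology}\label{s:top}

In this section we collect the facts on $G=\Cr_2(\IK)$ that will be needed later. Let $\WW_d$ be the projective space of non-zero triples $h=(h_0,h_1,h_2)$ of polynomials in $x,y$ of degree $\le d$. We also view them as ternary forms of degree $d$. Let $\HH_d\subset\WW_d$ consist of the triples for which $h_0\ne0$ and the map $q_d(h)=(h_1/h_0,h_2/h_0)$ is birational. The set $G_d=q_d(\HH_d(\IK))$ of maps of degree $\le d$ is given the quotient topology, and $G$ is the topological direct limit of the tower
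$$G_1\subset G_2\subset G_3\subset\cdots.$$
The following facts are proved in \cite[Lemma 2.4 and \S5]{BF}.

\begin{lemma}\label{l:BF}
The set $\HH_d$ is Zariski locally closed in $\WW_d$, and $q_d:\HH_d(\IK)\to G_d$ is proper. The space $G_d$ is locally compact and is a closed subspace of $G$. Each compact subset of $G$ lies in some $G_d$.
\end{lemma}

\begin{lemma}\label{l:sa}
The space $G_d$ can be identified with a semialgebraic set so that the map $q_d$ is semialgebraic. In particular, $G_d$ is a finite-dimensional separable ANR.
\end{lemma}

\begin{proof}
The equations $h_ih'_j=h_jh'_i$ define a closed semialgebraic equivalence relation on the compact semialgebraic set $\WW_d(\IK)$. By Brumfiel's theorem \cite{Br}, the quotient by such a relation is a compact semialgebraic set and the quotient map is semialgebraic. This map is closed and $\HH_d(\IK)$ is saturated, so the image of $\HH_d(\IK)$ is homeomorphic to $G_d$. Finally, a semialgebraic set is finite-dimensional and locally contractible, and hence is an ANR.
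\end{proof}

\section{Proof of Theorem~\ref{t:man}}\label{s:man}

We apply the following characterization from \cite{Sak}.

\begin{theorem}[Sakai]
Let $X$ be the direct limit of a tower of finite-dimensional metrizable compacta. Assume that for each finite-dimensional metrizable compactum $A$, every embedding of a closed set $B\subset A$ into $X$ extends to an embedding of a neighborhood of $B$. Then $X$ is homeomorphic to an open subset of $\IR^\infty$.
\end{theorem}

Exhaust each $G_d$ by compact sets $C_{d,i}$, each lying in the interior of the next. Then $G$ is the direct limit of the finite-dimensional metrizable compacta $\bigcup_{d\le i}C_{d,i}$.

Let $A\subset\IR^l$ be compact, $B\subset A$ be closed and non-empty, and $f:B\to G$ be an embedding. By Lemmas~\ref{l:BF} and \ref{l:sa}, $f$ extends to a map $F:A'\to G$ on a compact neighborhood $A'$ of $B$ in $A$. Put $C=F(A')$ and choose $N$ with $C^{-1}C\subset G_N$. The homomorphism
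$$u:\IR^{l+1}\to G,\qquad u(v)(x,y)=\Big(x+\sum_{i=1}^{l+1}v_iy^{N+i},\,y\Big),$$
is continuous and sends each $v\ne0$ outside $C^{-1}C$. The map $e(a)=\operatorname{dist}(a,B)\cdot(1,a)$ vanishes exactly on $B$ and is injective off $B$. Put $F'(a)=F(a)\circ u(e(a))$. This map extends $f$.

If $F'(a)=F'(a')$, then $u(e(a)-e(a'))\in C^{-1}C$. Hence $e(a)=e(a')$ and $F(a)=F(a')$, which gives $a=a'$. Thus $F'$ is an embedding. \qed

\section{Proof of Theorem~\ref{t:pi1}}\label{s:pi1}

By Theorems~\ref{t:BZ} and \ref{t:man}, the group $G$ has a universal covering group $\tilde G$. We shall construct a section $G\to\tilde G$ which is continuous along semialgebraic paths.

Let $\MM$ be the set of $2\times2$ matrices over $\IK[x]$ with non-zero determinant. Paths in $\MM$ are assumed to have bounded degree and continuous coefficients. A matrix acts on $y$ by a fractional linear transformation, which maps $\MM$ onto a subgroup $J_0\subset G$. For large $N$ the homotopy $(1-s)M+sx^NI$, $s\in[0,1]$, contracts any subset of bounded degree inside $\MM$. So we can lift a path from $I$ to $M$ to $\tilde G$, and its end depends only on $M$. This end is multiplicative in $M$. It is trivial for scalar matrices, since the homotopy keeps them scalar. We obtain a homomorphic section $j\mapsto\hat j$ over $J_0$ which is continuous along paths in $\MM$.

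\begin{claim}\label{c:lin}
The inclusion $\PGL_3(\IK)\subset G$ lifts to a continuous homomorphism $a\mapsto\tilde a$. Moreover, $\tilde a=\hat a$ for each map of the form $a(x,y)=(x,\alpha x+\beta y+\gamma)$.
\end{claim}

\begin{proof}
For $\IK=\IC$ the group $\pi_1(\PGL_3(\IC))$ is generated by the loop $(x,e^{i\varphi}y)$, which comes from $\MM$. The maps in the second assertion form a connected group, so both assertions follow.

For $\IK=\IR$ the group $\PGL_3(\IR)$ is connected, and its fundamental group is generated by the loop
$$\rho_\varphi(x,y)=\Big(\frac{x\cos\varphi-\sin\varphi}{x\sin\varphi+\cos\varphi},\ \frac{y}{x\sin\varphi+\cos\varphi}\Big),\qquad 0\le\varphi\le2\pi.$$
Write $\rho_\varphi=\tau m_\varphi\tau j_\varphi$, where $\tau(x,y)=(y,x)$, the map $m_\varphi\in J_0$ is given by the rotation matrix, and $j_\varphi(x,y)=(x,y/(x\sin\varphi+\cos\varphi))$. For any lift $\tau'$ of $\tau$, the path $\tau'\hat m_\varphi\tau'^{-1}\hat j_\varphi$ lifts $\rho_\varphi$. It is closed, which proves the first assertion. At $\varphi=\pi$ it equals $\hat j_\pi$, so $\tilde a=\hat a$ for $a=\rho_\pi=(x,-y)$. For maps with $\beta>0$ this equality holds by connectedness.
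\end{proof}

Let $g\in G$ fix the origin and be a local isomorphism there. The maps $g_s(x,y)=s^{-1}g(sx,sy)$ form a path from the differential $g_0\in\PGL_3(\IK)$ to $g_1=g$. Lift this path starting at $\tilde g_0$ and denote its end by $\tilde g$. The assignment $g\mapsto\tilde g$ is multiplicative, because $(gg')_s=g_sg'_s$. On projective maps it agrees with the lift from Claim~\ref{c:lin}.

Now let $f\in G$ be a local isomorphism at a point $z\in\IP^2(\IK)$. Write $f=agb$ with $g$ as above, $a,b\in\PGL_3(\IK)$ and $b(z)=0$. The element $\tilde f_z=\tilde a\tilde g\tilde b$ does not depend on $a,b$, and
\begin{equation}\label{e:mult}
\widetilde{(ff')}_z=\tilde f_{f'(z)}\,\tilde f'_z.
\end{equation}
Moreover, $\tilde f_z$ depends continuously on $(h,z)$ as long as $f=q_d(h)$ and the Jacobian of the ternary forms $h$ is non-zero at $z$. Indeed, $a$ and $b$ can locally be chosen continuously, and then $g_s$ is given by a triple whose coefficients are continuous in $(h,z,s)$.

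\begin{claim}
The element $\tilde f_z$ does not depend on $z$.
\end{claim}

\begin{proof}
It is locally constant in $z$. For $\IK=\IC$ this suffices, since the complement of a curve is connected.

Let $\IK=\IR$. It is enough to consider a dense set of points $z$, so by \eqref{e:mult} the maps satisfying the claim form a subgroup. This subgroup contains all maps that are local isomorphisms at every real point, because $\IP^2(\IR)$ is connected. It also contains each $j\in J_0$. Indeed, for a general $z$ write $j=agb$ with translations $a,b$. The path $ag_sb$ comes from a path in $\MM$ and starts at a map of the form considered in Claim~\ref{c:lin}. Hence $\tilde j_z=\hat j$.

By \cite[Theorem 1.1]{BM}, the group $\Cr_2(\IR)$ is generated by $\PGL_3(\IR)$, the maps $(1/x,1/y)$ and $((y^2+1)/x,y)$, and the standard quintic transformations. The two quadratic maps are products of elements of $J_0$ and $\tau$. The standard quintics are local isomorphisms at every real point. So our subgroup is all of $G$.
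\end{proof}

We have obtained a section $f\mapsto\tilde f$. Any loop in $G$ lies in some $G_d$, and by triangulating $G_d$ we can deform it to a semialgebraic loop. By semialgebraic choice, this loop has a semialgebraic lift to $\HH_d(\IK)$, which is continuous outside a finite set. The lift has one-sided limits everywhere, since $q_d$ is proper. So the loop is a concatenation of finitely many paths $q_d(h_\theta)$ with $h_\theta$ continuous. Near each value of $\theta$ we can find a fixed point $z$ at which the Jacobian of $h_\theta$ is non-zero. Therefore the section is continuous along the loop. Thus the loop lifts to a loop in $\tilde G$ and is null-homotopic. \qed

\section{Flat connections on pencils}\label{s:flat}

In this section $L$ is an algebraically closed field of characteristic zero and $F$ is an extension of $L$.

A {\em pencil} in $F$ is a subfield $L(u)$ with $u\in F\setminus L$. We usually denote it by $u$. Equivalently, a pencil is a two-dimensional $L$-subspace of $F$, considered up to multiplication by $F^*$; the subspace $\langle e,e'\rangle$ represents $L(e'/e)$. Three pencils, not necessarily distinct, form a {\em triangle} if they are represented by subspaces of one subspace of dimension $\le3$.

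\begin{definition}
A {\em flat connection} on $F$ assigns to each ordered pair of pencils an element $\omega(u,w)$ of a fixed group, so that $\omega(u_1,u_2)\omega(u_2,u_3)=\omega(u_1,u_3)$ for every triangle. In particular, $\omega(u,u)=1$.
\end{definition}

Let $F=L(x,y)$. A pair of pencils $(u,w)$ is an {\em edge} if $F=L(u,w)$, and the ends of edges are called {\em vertices}. A {\em path} is a sequence of vertices $u_0,\dots,u_m$ in which consecutive terms coincide or form an edge. Its {\em holonomy} is the product $\omega(u_0,u_1)\cdots\omega(u_{m-1},u_m)$.

We need two results on the group $\Cr_2(L)\cong\operatorname{Aut}_LF$, proved in \cite{Bl} and \cite[Theorem 1]{HZ}. Let $J$ be the stabilizer of the pencil $x$, and let $\sigma=(1/x,1/y)$ and $\tau=(y,x)$.

\begin{theorem}[Blanc]\label{t:Bl}
The group $\Cr_2(L)$ is the quotient of the amalgamated product of $J$ and $\PGL_3(L)$ along their intersection by the relation $\sigma\tau=\tau\sigma$.
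\end{theorem}

\begin{theorem}[Hed\'en-Zimmermann]\label{t:HZ}
The group of elements of $\Cr_2(L)$ mapping the line $x=y$ birationally onto itself is generated by $\sigma$ and its intersection with $\PGL_3(L)$.
\end{theorem}

\begin{proposition}\label{p:hol}
Any two vertices $u,w$ of $L(x,y)$ are joined by a path. For a flat connection $\omega$, the holonomy of this path depends only on $u$ and $w$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the groupoid of paths modulo two moves: deleting a repetition, and replacing a subpath $(u_1,u_2,u_3)$ by $(u_1,u_3)$ when the former is a triangle and the latter is a path. Holonomy is defined on $\Pi$. The group $\operatorname{Aut}_LF$ acts on $\Pi$ and is transitive on edges. The pairs $(g,\alpha)$, where $\alpha\in\Pi$ goes from $x$ to $gx$, form a group with the product $(g,\alpha)(g',\alpha')=(gg',\alpha\cdot g\alpha')$.

Lift $j\in J$ to this group using the constant path, and lift $a\in\PGL_3(L)$ using the path $(x,ax)$. The pencils $ax$ are pencils of lines. Any two distinct ones form an edge and any three form a triangle. So both lifts are homomorphisms, and they agree on the intersection. The lifts of $\sigma$ and $\tau$ commute, since $\sigma$ fixes the pencils $x$ and $y$. By Theorem~\ref{t:Bl} they extend to a homomorphism $g\mapsto(g,\alpha(g))$.

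Since $\alpha(gj)=\alpha(g)$ for $j\in J$, we may write $\alpha(g)=\alpha_{gx}$. The equality $\alpha(g\tau)=\alpha(g)\cdot(gx,gy)$ shows that each edge $(u,w)$ equals $\alpha_u^{-1}\alpha_w$ in $\Pi$. The same then holds for each path from $u$ to $w$.
\end{proof}

We denote this holonomy by $\hol_\omega(u,w)$. The next lemma concerns the restriction of a path to a curve.

\begin{lemma}\label{l:curve}
Let $\ord$ be a discrete valuation of $L(x,y)$, trivial on $L$, with residue field $K$. Let $u_0,\dots,u_m$ be a path given by units whose residues $\bar u_i$ lie outside $L$, and assume that $L(\bar u_0)=L(\bar u_m)=K$. Then for any flat connection $\omega$ on a transcendental extension of $K$ we have
$$\omega(\bar u_0,\bar u_1)\cdots\omega(\bar u_{m-1},\bar u_m)=1.$$
\end{lemma}

\begin{proof}
Fix a uniformizer $h$ and an element $z$ of the extension which is transcendental over $K$. For $e\ne0$ with $\ord e=n$ put $\ini(e)=\overline{e/h^n}\cdot z^n$. For a finite-dimensional $L$-subspace $W$, the span $\ini(W)$ of these initial forms is the associated graded space of $W$, so it has the same dimension. The map $\ini$ is multiplicative. Hence it sends pencils to pencils and triangles to triangles, and $\omega'(u,w)=\omega(\ini u,\ini w)$ is a flat connection on $L(x,y)$. Our product equals $\hol_{\omega'}(u_0,u_m)$.

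Let $S$ be the set of vertices that restrict isomorphically onto $K$. All of them have the same initial pencil $K$. By Proposition~\ref{p:hol}, it suffices to join $u_0$ to $u_m$ by a path in $S$.

For $u\in S$ the valuation is a place of degree one of the rational function field $L(x,y)$ over $L(u)$. So there are generators $u,w$ of $L(x,y)$ for which it is the order of vanishing along the line $u=w$. We may therefore assume that $u_0=x$, that $\ord$ is the order along $x=y$, and that $u_m=gx$ for an element $g$ of the group in Theorem~\ref{t:HZ}. This group preserves $S$. Its elements $g$ for which $gx$ can be joined to $x$ inside $S$ form a subgroup. The subgroup contains $\sigma$, which fixes the pencil $x$, and all projective elements $a$, for which $(x,ax)$ is a path. So it is the whole group.
\end{proof}

\section{Degenerations of paths}\label{s:deg}

Let $\kappa$ be an algebraically closed field of characteristic zero and let $L=\bigcup_n\kappa((t^{1/n}))$ be the field of Puiseux series. Denote its valuation ring by $V$ and the maximal ideal by $\mm$. The valuation of $L$ extends to the {\em Gauss valuation} $v$ of $F=L(x,y)$, whose value on a polynomial is the least value of its coefficients. Let $\OO$ be the valuation ring of $v$ and $e\mapsto\bar e$ be the map onto its residue field $\kappa(x,y)$.

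For a finite-dimensional subspace $W\subset F$, the image of $W\cap\OO$ in $\kappa(x,y)$ has the same dimension as $W$. This is seen by clearing denominators and using Gaussian elimination over $V$. Thus each pencil has a generator $u\in\OO$ with $\bar u\notin\kappa$, unique up to $\PGL_2(V)$. We always use such generators and call the pencil $\bar u$ the {\em reduction} of $u$.

The reduction of an edge need not be an edge. Nevertheless, we have

\begin{proposition}\label{p:spec}
Let $F=L(f_1,f_2)$, where $f_1,f_2\in\OO$ have algebraically independent residues. Let $u_0,\dots,u_m$ be a path from $x$ to $f_1$. Then $\bar f_1$ is a vertex of $\kappa(x,y)$, and for each flat connection $\omega$ on $\kappa(x,y)$ we have
$$\omega(\bar u_0,\bar u_1)\cdots\omega(\bar u_{m-1},\bar u_m)=\hol_\omega(x,\bar f_1).$$
\end{proposition}

The proof needs some preparation. For a subring $A\subset\OO$, let $A_\loc$ be its localization at the ideal of elements of positive value. The {\em chart} of an edge $(u,w)$ is the ring $R=V[u,w]_\loc$. Its residue field is $\kappa(R)=\kappa(\bar u,\bar w)$. There are two cases.
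\begin{itemize}
\item If $\bar u,\bar w$ are algebraically independent, then $v$ is the Gauss valuation in the variables $u,w$. So $R=\OO$ and $(\bar u,\bar w)$ is an edge of $\kappa(x,y)$. We put $\delta(R)=0$.
\item Otherwise $\kappa(R)$ has transcendence degree one, and $R/\mm R$ is the local ring of a curve in a plane over $\kappa$. It is a discrete valuation ring with residue field $\kappa(R)$. The images of $u,w$ form an edge in its fraction field $F_R$. We let $\delta(R)\ge1$ be the degree over $\kappa(R)$ of its algebraic closure in $\kappa(x,y)$.
\end{itemize}
A vertex $u$ is called {\em linear} for a chart $R$ if $R$ is the chart of some edge $(u,w)$ and $\kappa(R)=\kappa(\bar u)$.

\begin{lemma}\label{l:chart}
Let $u$ be a vertex of $F$.
\begin{enumerate}
\item There are edges $(u,w)$ with $\bar w\notin\kappa(\bar u)$, and all of them have the same chart $R_u$.
\item If $u$ is linear for a chart $R$, then $R_u$ depends only on $R$. Writing $R^+=R_u$, we have $\delta(R^+)<\delta(R)$, and the maximal ideal of $R$ lies in $\mm R^+$.
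\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\OO\cap L(u)=V[u]_\loc$. The chart of an edge $(u,w)$ equals $A[w]_\loc$.

(1) Take any edge $(u,w)$ and a field $L'=\kappa((t^{1/n}))$ such that $L'(u,w)=L'(x,y)$. If $\bar w\in\kappa(\bar u)$, subtract from $w$ the element of $\kappa(u)$ with the same residue, and divide by the power of $t^{1/n}$ that makes the value zero. Repeat this as long as the residue lies in $\kappa(\bar u)$. If the process never stopped, $w$ would be a limit of elements of $L'(u)$. Then $L'(u)$ would be dense in $L'(x,y)$, which is impossible since their residue fields differ. Hence
\begin{equation}\label{e:w}
w=r+\varepsilon w_1,\qquad r\in A,\quad 0\ne\varepsilon\in V,\quad w_1\in\OO,\quad\bar w_1\notin\kappa(\bar u),
\end{equation}
and $(u,w_1)$ is an edge of the required kind. Observe that
\begin{equation}\label{e:orth}
v(a+bw_1)=\min\{v(a),v(b)\}\quad\text{for all }a,b\in L(u).
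\end{equation}
For another such edge $(u,w_2)$, write $w_2=(a+bw_1)/(c+dw_1)$ with $a,b,c,d\in L(u)$ and $v(c+dw_1)=0$. By \eqref{e:orth} all four coefficients lie in $A$, so $w_2\in A[w_1]_\loc$. By symmetry the two charts coincide.

(2) Let $R$ be the chart of $(u,w)$, where $\bar w\in\kappa(\bar u)$. Then $\varepsilon\in\mm$ in \eqref{e:w}, and $R=A[h]_\loc$ for $h=\varepsilon w_1$. So $R\subset R_u$, and the maximal ideal $\mm R+hR$ of $R$ lies in $\mm R_u$. Either $R_u=\OO$, or $\kappa(R_u)$ is a proper algebraic extension of $\kappa(R)$. In both cases $\delta(R_u)<\delta(R)$.

It remains to describe $R_u$ without using $u$. Consider the elements $e\in R$ whose image in $R/\mm R$ is a uniformizer. Up to a unit of $R$, such an element has the form
$$e=a_0+a_1h+bh^2,\qquad a_0\in\mm A,\quad a_1\in A^*,\quad b\in A[h].$$
By \eqref{e:orth}, $v(e)=\min\{v(a_0),v(\varepsilon)\}$. So $v(\varepsilon)$ is the largest possible value of $v(e)$. If $e$ attains this value, then $a_0/\varepsilon\in A$ and
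$$e/\varepsilon=a_0/\varepsilon+(a_1+bh)w_1.$$
Since $a_1+bh$ is a unit of $R$, we get $R[e/\varepsilon]_\loc=R[w_1]_\loc=R_u$. The left-hand side is defined in terms of $R$ and $v$ alone.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:spec}]
Call a pair of vertices $(u,u')$ a {\em jump} if both are linear for the same chart $R$. In this case we can choose the generators so that $\bar u=\bar u'$. By Lemma~\ref{l:chart}, $R_u=R_{u'}=R^+$ and $u-u'\in\mm R^+$.

Call an edge {\em proper} if at most one of its ends is linear for its chart $R$. Then $R_u=R$ for one end $u$. The other end $w$ either has $R_w=R$, or is linear for $R$ and has $R_w=R^+$. An edge which is not proper is a jump.

It therefore suffices to prove the formula for all sequences $u_0,\dots,u_m$ from $x$ to $f_1$ in which each step is a jump or a proper edge. We use induction on $m$. Note that $R_x=R_{f_1}=\OO$.

If $R_{u_i}=\OO$ for all $i$, then each proper edge has the chart $\OO$ and reduces to an edge, while each jump reduces to a repetition. So $\bar u_0,\dots,\bar u_m$ is a path and we are done.

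Otherwise choose among the rings $R_{u_i}$ a ring $R$ with the largest $\delta(R)$. Let $u_{a+1},\dots,u_{b-1}$ be a maximal run of consecutive vertices with $R_{u_i}=R$. The step $(u_a,u_{a+1})$ is not a jump, since $R_{u_a}\ne R$. Nor can we have $R=R_{u_a}^+$, by the maximality of $\delta(R)$. Hence this step is an edge with the chart $R$, and $u_a$ is linear for $R$. The same holds for $(u_{b-1},u_b)$ and $u_b$.

Every proper edge inside the run has the chart $R$. The two ends of every jump inside the run define the same pencil in $F_R$. So the images of $u_a,\dots,u_b$ form a path in $F_R$. Their residues with respect to the valuation ring $R/\mm R$ are $\bar u_a,\dots,\bar u_b$, and both $\bar u_a$ and $\bar u_b$ generate $\kappa(R)$. Since $\kappa(x,y)$ is a transcendental extension of $\kappa(R)$, Lemma~\ref{l:curve} gives
$$\omega(\bar u_a,\bar u_{a+1})\cdots\omega(\bar u_{b-1},\bar u_b)=1=\omega(\bar u_a,\bar u_b).$$
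We can thus replace $u_a,\dots,u_b$ by the jump $(u_a,u_b)$ without changing the product, and the inductive hypothesis applies.
\end{proof}

\section{Period polynomials and characteristic classes}\label{s:char}

From now on $G=\Cr_2(\IC)$, and all homology and cohomology groups have rational coefficients. In this section we construct cohomology classes on the spaces $G_d$.

For even $k\ge2$, let $E_k$ be the space of rational binary forms of degree $k$ such that $\eta(a,b)=\eta(-a,b)=-\eta(b,a)$. Let $A_k$ be the space of forms of degree $k$ on the plane $a+b+c=0$ which are alternating under permutations of $a,b,c$. Consider the map
$$\Sigma:E_k\to A_k,\qquad\Sigma\eta=\eta(a,b)+\eta(b,c)+\eta(c,a).$$
Its kernel is the space of even period polynomials. By the Eichler-Shimura theorem (see \cite[\S1.1]{KZ}) and the dimension formula for modular forms,
$$\dim\ker\Sigma=\dim S_{k+2}+1=\lfloor(k+2)/4\rfloor-\lfloor k/6\rfloor.$$
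Counting monomials gives $\dim E_k=\lfloor(k+2)/4\rfloor$. An alternating form is the product of $(a-b)(b-c)(c-a)$ with a polynomial in $ab+bc+ca$ and $abc$, so $\dim A_k=\lfloor k/6\rfloor$. Hence $\Sigma$ is surjective.

The kernel contains $a^k-b^k$. So its subspace defined by $\eta(a,0)=0$ has dimension $\dim S_{k+2}$, and we fix a basis $(\eta_{k,i})_i$ of this subspace. For instance, for $k=10$ we can take $a^2b^2(a^2-b^2)^3$.

Let $\UU=\bigoplus_k\UU_k$ be the free associative $\IQ$-algebra on generators $s_{k,i}$ of weight $k$, one for each $\eta_{k,i}$. An element is {\em decomposable} if it is a combination of words of length $\ge2$.

\begin{lemma}\label{l:chi}
There is a series $\chi(a,b)\in\prod_k\IQ[a,b]_k\otimes\UU_k$, even in both variables, such that
\begin{enumerate}
\item $\chi(a,a)=1$ and $\chi(a,b)\chi(b,a)=1$;
\item $\chi(a,b)\chi(b,c)\chi(c,a)=1$ if $a+b+c=0$;
\item $\chi\equiv1+\sum_{k,i}\eta_{k,i}s_{k,i}$ modulo decomposable elements.
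\end{enumerate}
\end{lemma}

\begin{proof}
We take $\chi=\exp(\sum_k\eta_k)$ with $\eta_k\in E_k\otimes\UU_k$, which ensures evenness and (1). Suppose that the terms $\eta_j$, $j<k$, have been chosen so that the product in (2) formed from them is $1+\theta+\cdots$, where $\theta$ has weight $k$ and the dots have higher weight. This product involves only generators of weight $<k$, so $\theta$ is decomposable. A cyclic permutation of $a,b,c$ conjugates the product, and a transposition replaces it by a conjugate of its inverse. Hence $\theta$ is alternating, and $\theta=\Sigma\theta'$ for a decomposable $\theta'\in E_k\otimes\UU_k$. Put $\eta_k=\sum_i\eta_{k,i}s_{k,i}-\theta'$.
\end{proof}

For a space $B$ consider the multiplicative group
$$\Gamma(B)=1+\prod_{k>0}H^{2k}(B)\otimes\UU_k.$$
For a complex vector bundle $U$ of rank two over $B$, put $p(U)=c_1(U)^2-4c_2(U)$. This is the square of the difference of the Chern roots, so it is unchanged when $U$ is tensored with a line bundle. For two such bundles define $\chi(U,U')\in\Gamma(B)$ by substituting $a^2=p(U)$ and $b^2=p(U')$.

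\begin{lemma}\label{l:three}
If $U_1,U_2,U_3$ are rank two subbundles of a rank three bundle over a complex variety, then $\chi(U_1,U_2)\chi(U_2,U_3)=\chi(U_1,U_3)$.
\end{lemma}

\begin{proof}
It suffices to treat the universal case, which is an identity in the $\mathrm{GL}_3$-equivariant cohomology of $(\IP^2)^3$. This ring embeds into the equivariant cohomology for the diagonal torus, and the latter embeds into that of the fixed points. At a fixed point each $U_i$ is a coordinate plane, and $p(U_i)=(t_j-t_l)^2$ for two of the coordinate characters $t_1,t_2,t_3$. The identity follows from Lemma~\ref{l:chi}(1) if two planes coincide, and from Lemma~\ref{l:chi}(1,2) otherwise.
\end{proof}

For an algebraically closed field $L\supset\IC$, let $\Gamma(L)$ be the direct limit of the groups $\Gamma(B)$ over all smooth projective models $B$ of subfields of $L$ finitely generated over $\IC$. A surjective morphism of smooth projective varieties is injective on cohomology. So each $\Gamma(B)$ is a subgroup of $\Gamma(L)$.

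Let $\Gr$ denote the Grassmannian of planes in the space of complex polynomials in $x,y$ of some sufficiently large bounded degree. A pencil in $L(x,y)$ is represented by an $L$-point of $\Gr$. This point extends to a morphism $U:B\to\Gr$ on some model, and we use the same letter $U$ for the induced rank two bundle. Multiplying the plane by a polynomial tensors $U$ with a line bundle, after passing to a larger model. So the class $p(U)$ depends only on the pencil. By Lemma~\ref{l:three}, the formula $\omega(u,u')=\chi(U,U')$ defines a flat connection on $L(x,y)$ with values in $\Gamma(L)$. For $f=(f_1,f_2)\in\Cr_2(L)$ we put
$$c(f)=\hol_\omega(x,f_1)\in\Gamma(L).$$

\begin{definition}
A {\em marked family} of degree $d$ consists of a smooth irreducible quasi-projective complex variety $M$ and morphisms $h:M\to\WW_d$ and $U_0,\dots,U_m:M\to\Gr$. We require that at the geometric generic point of $M$ the triple $h$ lies in $\HH_d$ and the pencils $U_0,\dots,U_m$ form a path from $x$ to $h_1/h_0$. Its {\em class} is
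$$c(M)=\chi(U_0,U_1)\cdots\chi(U_{m-1},U_m)\in\Gamma(M).$$
The family is {\em regular} if $h(M)\subset\HH_d$. It then defines a continuous map $f_M:M\to G_d$.
\end{definition}

If $M$ is projective, then by definition $c(M)=c(f)$, where $f$ is the generic member of the family.

\begin{lemma}\label{l:restr}
Let $X$ be a projective marked family of degree $d$, and let $j:Z\to X$ be a morphism from a smooth irreducible projective variety. Assume that $h\circ j$ sends the generic point of $Z$ into $\HH_d$, and let $f\in\Cr_2(\IC(Z))$ be the resulting map. Then $j^*c(X)=c(f)$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the algebraic closure of $\IC(Z)$ and $z\in X(\kappa)$ be the point defined by $j$. Send local parameters of $X_\kappa$ at $z$ to elements of $t\kappa[[t]]$ that are algebraically independent over $\kappa$. This gives a $\kappa[[t]]$-point of $X$ which passes through $z$ and dominates $X$. Over the field of Puiseux series we obtain a birational map $(f_1,f_2)$ with reduction $f$, and a path from $x$ to $f_1$ with reduction $U_0(z),\dots,U_m(z)$. Now apply Proposition~\ref{p:spec} to the connection on $\kappa(x,y)$ with values in $\Gamma(\kappa)$.
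\end{proof}

To descend these classes to $G_d$, we use the following results of Deligne \cite[5.3.5, 8.2.4, 8.2.5, 8.3.5]{De}.
\begin{itemize}
\item[(D1)] The \v Cech nerve of a proper surjection of locally compact Hausdorff spaces computes the sheaf cohomology of the target.
\item[(D2)] For a projective variety $Y$, the group $H^n(Y)$ has weights $\le n$ and is pure of weight $n$ if $Y$ is smooth. The kernel of the pull-back to a resolution of $Y$ is the part of weight $<n$.
\item[(D3)] For a simplicial variety $X_\bullet$, the spectral sequence $E_1^{p,q}=H^q(X_p)\Rightarrow H^{p+q}(X_\bullet)$ consists of mixed Hodge structures.
\end{itemize}

\begin{proposition}\label{p:desc}
For every $d$ there is $\xi_d\in\Gamma(G_d)$ such that $f_M^*\xi_d=c(M)$ for each regular marked family $M$ of degree $\le d$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:hol} and resolution of singularities, each irreducible component of the closure of $\HH_d$ is the image of a projective marked family. Let $X$ be the disjoint union of these families, one for each component, and let $c(X)\in\Gamma(X)$ be the resulting class. The preimage $X^\circ$ of $\HH_d$ is open in $X$, and $X^\circ\to G_d$ is a proper surjection.

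Let $X_p^\circ$ be the fiber product of $p+1$ copies of $X^\circ$ over $G_d$. It is Zariski closed in $(X^\circ)^{p+1}$. Its closures $X_p\subset X^{p+1}$ form a simplicial projective variety with $X_0=X$.

Let $Z$ be a resolution of an irreducible component of $X_1$. The two projections $Z\to X$ define the same birational map at the generic point of $Z$. By Lemma~\ref{l:restr}, the two pull-backs of $c(X)$ to $Z$ coincide. So if $\gamma\in H^{2k}(X)$ is any coefficient of $c(X)$, then its differential $d_1\gamma\in H^{2k}(X_1)$ has weight $<2k$, by (D2). But the image of $H^{2k}(X)$ under $d_1$ is pure of weight $2k$. Hence $d_1\gamma=0$.

For $r\ge2$ the differential $d_r$ maps the pure structure $E_r^{0,2k}$ of weight $2k$ to a subquotient of $H^{2k-r+1}(X_r)$. It vanishes by (D2) and (D3). Thus $\gamma$ extends to a class on $X_\bullet$. Restrict this class to $X_\bullet^\circ$ and apply (D1); sheaf and singular cohomology of $G_d$ agree by Lemma~\ref{l:sa}. Doing this for all coefficients, we get $\xi_d\in\Gamma(G_d)$ whose pull-back to $X^\circ$ is the restriction of $c(X)$.

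Now let $M$ be a regular marked family of degree $\le d$, viewed as mapping into $\HH_d$. The map $M\times_{\HH_d}X^\circ\to M$ is projective and surjective. Resolving a suitable closed subvariety of its source, we obtain a smooth irreducible variety $M'$, a proper generically finite surjection $M'\to M$, and a compatible map $M'\to X^\circ$. Choose a smooth projective compactification $Z$ of $M'$ to which the map to $X$ and the maps $U_i$ of $M$ extend. Then $Z$ is a projective marked family, and by Lemma~\ref{l:restr} the pull-back of $c(X)$ is $c(Z)$. Hence $f_M^*\xi_d$ and $c(M)$ have the same pull-back to $M'$. The map $H^*(M)\to H^*(M')$ is injective, since its composition with the Gysin map is multiplication by the degree. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

We give $H_*(G)$ the Pontryagin product induced by $(f,g)\mapsto g\circ f$. The choice of order is immaterial, since inversion identifies $G$ with its opposite group. Then $H_*(G)$ is a connected cocommutative graded Hopf algebra. We use two results from \cite{MM}. First, every such Hopf algebra over $\IQ$ is generated by its primitive elements. Second, the Hurewicz map identifies $\pi_*(G)\otimes\IQ$ with the Lie algebra of primitive elements of $H_*(G)$.

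Let $\mathcal A\subset H_*(G)$ be spanned by the classes $(f_M)_*z$, where $M$ is a regular marked family and $z\in H_*(M)$.

\begin{claim}\label{c:hom}
The space $\mathcal A$ is a Hopf subalgebra, and the formula
$$\Lambda\big((f_M)_*z\big)=\langle c(M),z\rangle$$
defines an algebra homomorphism $\Lambda:\mathcal A\to\UU$, which sends degree $2k$ to weight $k$.
\end{claim}

\begin{proof}
A linear relation between finitely many classes $(f_M)_*z$ already holds in $H_*(G_d)$ for all large $d$. Pairing it with the class $\xi_d$ from Proposition~\ref{p:desc}, we see that $\Lambda$ is well defined.

Let $(M,h,U_i)$ and $(M',h',U'_i)$ be regular marked families. Substituting the forms $h$ into $h'$ gives a family over $M\times M'$ representing $f_{M'}\circ f_M$. We mark it by the path $(U_i)$, followed by the planes obtained from the $U'_i$ by the same substitution. This substitution is an injective linear map, defined up to a scalar. So it changes the bundles $U'_i$ only by tensoring with a line bundle, and $c(M\times M')=c(M)\times c(M')$. It follows that $\mathcal A$ is a subalgebra and $\Lambda$ is multiplicative. Being a sum of images of coalgebra maps, $\mathcal A$ is also a subcoalgebra.
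\end{proof}

\begin{claim}\label{c:onto}
Each generator $s_{k,i}$ lies in $\Lambda(\mathcal A)$ modulo decomposable elements.
\end{claim}

\begin{proof}
Fix $N\ge k$. Let $E$ be the space of quadruples $(A,B,C,D)$ of non-zero complex polynomials of degree $\le N$ in one variable. Put
$$x'=xA(y),\qquad y'=yB(x'),\qquad x''=\frac{x'}{C(y')},\qquad y''=\frac{y'}{D(x'')}.$$
Then $x,y,x',y',x'',y''$ is a path, so the map $(x'',y'')$ is birational. The torus $T=(\IC^*)^2$ acts freely on $E$ by
$$(\lambda,\mu)\cdot(A,B,C,D)=\big(\lambda A(t),\ \mu B(t/\lambda),\ \lambda C(t/\mu),\ \mu D(t)\big).$$
This action multiplies $x'$ and $C(y')$ by $\lambda$, multiplies $y'$ by $\mu$, and fixes $x''$ and $y''$.

The quotient $M=E/T$ is smooth and quasi-projective: it is an open subset of a vector bundle over a $\IP^N$-bundle over $\IP^N$. Since $E$ is $2N$-connected, $H^{2k}(M)$ is the space of forms of degree $k$ in the Chern classes $a,b$ of the characters $\lambda,\mu$.

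Put $\Delta=C(y')^ND(x'')$. The triple of polynomials
$$h=\big(C(y')\Delta,\ x'\Delta,\ y'C(y')^{N+1}\big)$$
represents $(x'',y'')$ and is multiplied by $\lambda^{N+1}\mu$ under the action. So it defines a morphism from $M$ to some $\HH_d$. The planes
$$\langle1,x\rangle,\quad\langle1,y\rangle,\quad\langle1,x'\rangle,\quad\langle1,y'\rangle,\quad\langle C(y'),x'\rangle$$
turn $M$ into a regular marked family. Their classes $p$ are $0,0,a^2,b^2,0$. Since $\eta_{k,i}(a,0)=0$, Lemma~\ref{l:chi} shows that the part of weight $k$ of
$$c(M)=\chi(0,a)\chi(a,b)\chi(b,0)$$
is $\sum_i\eta_{k,i}(a,b)s_{k,i}$ modulo decomposable elements. The classes $\eta_{k,i}(a,b)\in H^{2k}(M)$ are linearly independent. Pairing with dual homology classes proves the claim.
\end{proof}

The algebra $\mathcal A$ is generated by its primitive elements. So by Claims~\ref{c:hom} and \ref{c:onto} there are primitive elements $z_{k,i}\in\mathcal A$ of degree $2k$ with $\Lambda(z_{k,i})\equiv s_{k,i}$ modulo decomposable elements. Let $\Phi:\UU\to\mathcal A$ be the homomorphism sending $s_{k,i}$ to $z_{k,i}$. Then $\Lambda\Phi$ is a graded endomorphism of $\UU$ which induces the identity modulo decomposable elements. It is surjective by induction on the weight, and hence bijective, because each $\UU_k$ is finite-dimensional.

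Therefore $\Phi$ is injective, and the elements $z_{k,i}\in\pi_{2k}(G)\otimes\IQ$ freely generate a free Lie algebra. For $k=w-2$ there are $\dim S_w$ of them, and their degree is $2w-4$. \qed

\end{document}
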